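\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Reg}{\mathcal R}
\newcommand{\cov}{\mathcal N}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\title{Curve Shortening Flow of Continuous Space Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Curve Shortening flow can be started, by approximation, from any continuous closed curve in $\R^n$ and continued through its singularities until extinction. If the curve is H\"older continuous with exponent greater than $1/2$, the flow is unique and is stable under all perturbations that are small in the uniform norm. Uniqueness fails at exponent $1/2$.

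As an application, we show that a Brownian loop in any dimension $n\geq2$ is almost surely the initial curve of exactly one flow, and that the flows of all uniform approximations of the loop converge to this flow.
\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Background}
A family of immersed closed curves $\gamma:S^1\times[0,T)\to\R^n$, where $S^1=\R/2\pi\mathbb Z$ and $n\geq2$, moves by Curve Shortening flow (CSF) if
\begin{equation}\label{csf}
\gamma_t=\gamma_{ss},\qquad \partial_s=|\gamma_u|^{-1}\partial_u .
\end{equation}
We write $\gamma(t)=\gamma(\cdot,t)$, and denote the curvature by $k=|\gamma_{ss}|$ and the length by $L$.

Embedded planar curves shrink to round points \cite{GH,Grayson}. They also obey the avoidance principle, so a curve can be trapped between two others, however much it oscillates. This underlies Lauer's theory of CSF for planar Jordan curves \cite{Lauer}.

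Space curves can pass through each other and can become singular before they disappear. Altschuler and Grayson \cite{AG}, following a suggestion of Calabi, flowed through singularities by approximating with curves in a larger space. H\"attenschweiler \cite{Hat} used approximations with convex projections, and Sun \cite{Sun1} proved that every curve with a one-to-one convex projection stays smooth until it shrinks to a point.

This leads to a basic question. If two curves in $\R^n$ are close in the uniform norm, do their flows stay close, before and after singularities? The curves may have very different lengths, and there is no region between them in which to trap a solution. We answer this question with an explicit estimate, and we deduce that CSF is globally well posed in every codimension for a class of initial curves that is optimal in the H\"older scale.

\subsection*{Notation}
A \emph{closed curve} is a continuous map $S^1\to\R^n$. We regard $\R^n$ as a subspace of $\R^N$ for $N\geq n$. A \emph{partition} is a division of $S^1$ into finitely many consecutive closed arcs.

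\subsubsection*{Convex projections}
A smooth immersed closed curve is \emph{admissible} if its orthogonal projection to some $2$-plane is a one-to-one map onto a convex curve. For any smooth map $\alpha:S^1\to\R^n$ and $\epsilon>0$, the \emph{wave approximation} of \cite{Hat},
\[
u\mapsto(\alpha(u),\epsilon\cos u,\epsilon\sin u)\in\R^{n+2},
\]
is admissible. So every closed curve is a uniform limit of admissible curves.

\subsubsection*{Spanning area}
For Lipschitz closed curves $\alpha_1,\dots,\alpha_q$, consider Lipschitz maps from a sphere with $q$ holes whose restriction to the $i$-th boundary circle is $\alpha_i\circ\varphi_i$, with $\varphi_i$ Lipschitz of degree $\pm1$. Let $\A(\alpha_1,\dots,\alpha_q)$ be the infimum of their areas, counted with multiplicity. We put
\[
d(\alpha,\beta):=\A(\alpha,\beta).
\]
This is the least area of a homotopy between the two unoriented curves.

\subsubsection*{Weak flows}
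\begin{defi}\label{def weak}
A \emph{weak flow} consists of an \emph{extinction time} $T\in[0,\infty)$, an open set $\Reg\subset(0,T)$ of full measure, called the set of \emph{regular times}, and smooth immersed closed curves $\gamma(t)$, $t\in\Reg$. For $t\geq T$ we let $\gamma(t)$ be a constant curve. We require:
\begin{enumerate}[label=(\roman*)]
\item On each component $(a,b)$ of $\Reg$, $\gamma$ is a smooth solution of \eqref{csf} whose curvature is unbounded as $t\to b$.
\item For each $t_0>0$ there is $C(t_0)$ such that $d(\gamma(t),\gamma(t'))\leq C(t_0)|t-t'|$ for all $t,t'\geq t_0$ in $\Reg\cup[T,\infty)$.
\end{enumerate}
\end{defi}
Condition (ii) forbids jumps and sudden vanishing. We identify weak flows that differ only by reparametrization.

\begin{defi}
Weak flows $\gamma^j$ in $\R^N$ \emph{converge} to a weak flow $\gamma$ if $T_j\to T$ and, for every compact interval $J\subset\Reg$, we have $J\subset\Reg_j$ for large $j$ and $\gamma^j\to\gamma$ smoothly on $S^1\times J$ after reparametrization.

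A \emph{limit flow} of a closed curve $\gamma_0$ is a limit of the flows of admissible curves, in some $\R^N$, that converge uniformly to $\gamma_0$.

A weak flow \emph{attains} $\gamma_0$ if $T>0$ and there are homeomorphisms $\varphi_t$ of $S^1$ such that $\|\gamma(t)-\gamma_0\circ\varphi_t\|_\infty\to0$ as $t\to0$ in $\Reg$.
\end{defi}

\subsubsection*{Thin curves and reduced curves}
\begin{defi}
A closed curve $\gamma_0$ is \emph{thin} if
\[
Q(\gamma_0):=\inf_{\text{partitions }\{I_i\}}\ \sum_i\big(\diam\gamma_0(I_i)\big)^2=0 .
\]
It is \emph{reduced} if, whenever $v<w\leq v+2\pi$ and $\gamma_0(v)=\gamma_0(w)$, the loop $\gamma_0|_{[v,w]}$ is noncontractible in some neighborhood of its image.
\end{defi}
The second condition excludes arcs that are traced and then immediately retraced, which the flow erases at once.

\subsection*{Statement of the main results}
\begin{thm}\label{main}
Let $\gamma_0$ be a continuous closed curve in $\R^n$, and let $N\geq n$.
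\begin{enumerate}[label=(\alph*)]
\item If admissible curves in $\R^N$ converge uniformly to $\gamma_0$, then a subsequence of their flows converges to a weak flow in $\R^n$. In particular $\gamma_0$ has a limit flow.
\item If $\gamma_0$ is thin, it has exactly one limit flow $\gamma$. If $\gamma_0^j$ are any closed curves in $\R^N$ converging uniformly to $\gamma_0$, and $\gamma^j$ is any limit flow of $\gamma^j_0$, then $\gamma^j$ converges to $\gamma$.
\item If $\gamma_0$ is reduced, every limit flow of $\gamma_0$ attains $\gamma_0$.
\item If $\gamma_0$ is thin, every weak flow that attains $\gamma_0$ is its limit flow.
\end{enumerate}
\end{thm}

The theorem rests on two estimates whose constants do not depend on the dimension. The first takes the place of the avoidance principle.

\begin{thm}\label{stability}
Let $\alpha,\beta$ be limit flows of closed curves $\alpha_0,\beta_0$. Suppose that $I_1,\dots,I_m$ is a partition and that $\alpha_0(I_i)\cup\beta_0(I_i)$ lies in a closed ball of radius $r_i$ for each $i$. Then
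\[
|T_\alpha-T_\beta|\leq\frac12\sum_ir_i^2,
\qquad
d(\alpha(t),\beta(t))\leq\pi\sum_ir_i^2\quad\text{for }t>\frac12\max_ir_i^2,
\]
the latter at all times at which both curves are defined.
\end{thm}

The first inequality is an equality for a circle and its center. If $\alpha_0$ has length $L$ and $\|\alpha_0-\beta_0\|_\infty\leq\epsilon\leq L$, we may take $m\leq L/\epsilon$ and $r_i=2\epsilon$. Then $|T_\alpha-T_\beta|\leq2L\epsilon$, and $d(\alpha(t),\beta(t))\leq4\pi L\epsilon$ for $t>2\epsilon^2$, with no further assumption on $\beta_0$.

For the second estimate, let $\cov(\gamma_0,r)$ be the least number of arcs in a partition such that the image of each arc lies in an open ball of radius $r$.

\begin{thm}\label{length}
Every smooth solution of \eqref{csf} with initial curve $\gamma_0$ satisfies, for $t>0$,
\[
L(\gamma(t))\leq9\sqrt t\;\cov(\gamma_0,\sqrt t),
\qquad
\int_{\gamma(t)}k\,ds\leq9\,\cov(\gamma_0,\sqrt{t/2}).
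\]
\end{thm}

\subsubsection*{Proof strategy}
For Theorem \ref{length} we solve the heat equation on the moving curve with a step function as initial value. A barrier shows that the step stays steep, so its transition region is short. A variance computation shows that the transition regions of $\cov(\gamma_0,\sqrt t)$ steps cover the curve.

For Theorem \ref{stability}, note that $d(\alpha_0,\beta_0)$ can be arbitrarily large. However, the two curves together with $m$ small loops span a surface of area zero. We let the small loops move by CSF too. By the Gauss--Bonnet formula, each of them adds area at rate at most $2\pi$, and the $i$-th one is gone by time $r_i^2/2$. Sun's theorem lets us work with curves that stay smooth and embedded until they vanish.

\subsubsection*{Examples}
By a \emph{Brownian loop} we mean a Brownian bridge from $0$ to $0$ on $[0,2\pi]$.
\begin{prop}\label{examples}\leavevmode
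\begin{enumerate}[label=(\alph*)]
\item Curves of finite $p$-variation with $p<2$ are thin. This includes rectifiable curves and $C^{0,\theta}$ curves with $\theta>1/2$. Thin curves form a dense $G_\delta$ subset of $C^0(S^1,\R^n)$.
\item Locally injective closed curves are reduced.
\item A Brownian loop in $\R^n$, $n\geq2$, is almost surely thin and reduced.
\item There is a $C^{0,1/2}$ closed curve in $\R^2$ that has two limit flows with different extinction times.
\end{enumerate}
\end{prop}

\subsection*{Previous results}
Flows through singularities were constructed for immersed planar curves in \cite{Angenent,AG}, and weak solutions in $\R^n$ in \cite[\S5.5]{Hat}. Area estimates between two solutions go back to \cite{AG}. Perelman \cite{Perelman}, adapting an argument of Hamilton \cite{Hamilton}, estimated the areas of minimal discs and annuli bounded by moving curves, and used the decay of length to find times of bounded curvature. We use both of these ideas. The estimate for annuli controls approximations of bounded length. The new step in Theorem \ref{stability}, which removes every such bound, is the use of additional boundary curves that become extinct.

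For rough initial data, Lauer \cite{Lauer} proved a planar length estimate by counting intersections. He showed that the level set flow of a planar Jordan curve is smooth if the curve has zero area and fattens otherwise, and he solved the Cauchy problem for Jordan curves of finite length; see also \cite{Lauer2}. He asked to what extent smooth approximations define an evolution of a uniform limit of embedded curves. In higher codimension, Hershkovits \cite{Her} constructed a smooth flow, for a short time, from sufficiently Reifenberg flat sets. Theorem \ref{main} needs no planarity, embeddedness or flatness, and it holds up to extinction.

We do not claim that thinness is necessary for uniqueness, or that the singular times are finite in number. Our flows are also not assigned a curve at singular times; for the planar limit curve at the first such time, see \cite{ASS}.

\subsection*{Applications}
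Theorem \ref{main} and Proposition \ref{examples} give the following at once.
\begin{cor}
Every Jordan curve in $\R^n$ is attained by a weak flow. Every locally injective closed curve that is rectifiable, or of class $C^{0,\theta}$ with $\theta>1/2$, is attained by exactly one weak flow.
\end{cor}
\begin{cor}
Almost surely, a Brownian loop in $\R^n$, $n\geq2$, is attained by exactly one weak flow. The limit flows of every sequence of closed curves converging uniformly to the loop converge to this flow.
\end{cor}
Thus, unlike the solution of a stochastic differential equation, the limit does not depend on the L\'evy areas of the approximations. We record two more consequences.
\begin{cor}\label{subadditive}
If $\alpha_0,\beta_0$ are thin closed curves with a common base point, the extinction time of their concatenation satisfies $T(\alpha_0*\beta_0)\leq T(\alpha_0)+T(\beta_0)$.
\end{cor}
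\begin{cor}\label{round}
Let $\gamma_0\subset\R^N$ be an admissible curve or a smooth embedded planar curve. There is $\epsilon>0$ such that every limit flow of every closed curve in $\R^N$ within uniform distance $\epsilon$ of $\gamma_0$ is smooth just before extinction and shrinks to a round point.
\end{cor}

\subsection*{Outline of the paper}
\S2 collects facts about CSF and the spanning area. \S3 proves Theorem \ref{length} and Theorem \ref{main}(a). \S4 proves Theorem \ref{stability}. \S5 shows that $d$ separates immersed curves and proves Theorem \ref{main}(b) and (d). \S6 proves Theorem \ref{main}(c). \S7 treats the examples and the last two corollaries.

\section{Some facts about the flow and the spanning area}

\subsection*{Smooth solutions}
We use the following standard facts; see \cite{AG,Altschuler}, and \cite{YJ} for $n\geq4$. A smooth immersed closed curve has a unique maximal solution, which continues as long as $k$ is bounded. On compact time intervals it depends continuously on the initial curve in the $C^\infty$ topology. A bound on $k$ gives bounds on all derivatives of $\gamma_{ss}$ at later times. One has
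\begin{gather}
\partial_t\,ds=-k^2ds,\qquad \partial_t\partial_s=\partial_s\partial_t+k^2\partial_s,\label{commute}\\
(k^2)_t=(k^2)_{ss}-2|\gamma_{sss}^\perp|^2+2k^4,\label{k2}\\
(\partial_t-\partial_s^2)\big(|\gamma-p|^2+2t\big)=0\quad\text{for every }p\in\R^n.\label{sphere}
\end{gather}
By \eqref{k2}, $h=\sqrt{k^2+\epsilon}$ satisfies $h_t\leq h_{ss}+k^2h$. Letting $\epsilon\to0$, we see that $\int k\,ds$ is nonincreasing. By \eqref{sphere}, a solution that starts in a ball of radius $r$ stays in it and exists for time at most $r^2/2$.

\begin{thm}[{Sun \cite[Theorem 1.5]{Sun1}}]\label{sun}
Let $\gamma$ be the maximal solution, on $[0,T)$, starting at an admissible curve. For $0<t<T$ the projection of $\gamma(t)$ is an embedding with positive curvature. As $t\to T$, $\gamma(t)$ shrinks to a point.
\end{thm}
We call such a solution an \emph{admissible flow}. Sun \cite{Sun2} later proved that the point is round. We need this only for Corollary \ref{round}.

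The next lemma is of a well known type.
\begin{lem}\label{energy}
If $\int k^2ds\leq M$ at time $t_0$, then the solution exists on $[t_0,t_0+\frac1{8M^2}]$ and satisfies $(t-t_0)k^2\leq 3e^6$ there.
\end{lem}
\begin{proof}
Put $E=\int k^2ds$, $F=\int|\gamma_{sss}^\perp|^2ds$ and $K=\max k^2$. Fenchel's inequality gives $LE\geq4\pi^2$, so
\[
K\leq E/L+2\sqrt{EF}\leq E^2+2\sqrt{EF}.
\]
By \eqref{commute} and \eqref{k2},
\[
E'\leq-2F+KE\leq-F+2E^3 .
\]
On the part of the stated interval where the solution exists, we get in turn $E\leq2M$, $\int F\,dt\leq3M$ and $\int K\,dt\leq3$. The maximum principle gives $K'\leq2K^2$, so $K(t)\leq e^6K(t')$ for $t'\leq t$. Integrating in $t'$ proves the bound on $k$, and the bound lets us continue the solution.
\end{proof}

\subsection*{The spanning area}
Orthogonal projections do not increase area, so $\A$ does not change when we enlarge the ambient space.
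\begin{lem}\label{area facts}
For Lipschitz closed curves:
\begin{enumerate}[label=(\alph*)]
\item $|\A(\alpha,\alpha_2,\dots,\alpha_q)-\A(\beta,\alpha_2,\dots,\alpha_q)|\leq d(\alpha,\beta)$.
\item $\A(\alpha_1,\dots,\alpha_q)\leq\A(\alpha_1,\dots,\alpha_p)+\A(\alpha_{p+1},\dots,\alpha_q)$, and adding a constant curve to a list does not change $\A$.
\item $d(\alpha,\beta)\leq\|\alpha-\beta\|_\infty\max\{L(\alpha),L(\beta)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Lipschitz maps of the circle with the same degree are Lipschitz homotopic, and the composition of such a homotopy with $\alpha_i$ has area zero. So in the definition of $\A$ we may take the $\varphi_i$ to be diffeomorphisms. Then (a) follows by gluing on an annulus. For (b), a spanning map can be made constant on a small disc without changing its area. We may then remove that disc, or join two such discs by a tube mapped to a segment. Conversely a constant boundary curve can be capped by a constant disc. For (c), use the linear homotopy.
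\end{proof}

A smooth solution sweeps out area at the rate $\int k\,ds$. By Theorem \ref{sun} and Lemma \ref{area facts}(c), an admissible flow is therefore a weak flow with $\Reg=(0,T)$ and
\begin{equation}\label{Lipschitz constant}
C(t_0)=\int_{\gamma(t_0)}k\,ds\qquad(0\leq t_0<T).
\end{equation}
It is a limit flow of its own initial curve. Also, mollification followed by the wave approximation approximates any Lipschitz closed curve by admissible curves, both uniformly and in $d$.

\subsection*{Minimal surfaces}
We use the solution of the Douglas problem \cite{Douglas,Jost}, in the form that allows disconnected surfaces (see \cite[\S1]{CF}), together with the classical boundary regularity theory (\cite{HH} and \cite[Chapter 2]{DHT}).
\begin{thm}\label{douglas}
Given $q$ disjoint smooth embedded closed curves in $\R^N$, there is a map $X:\Sigma\to\R^N$ of least area among all compact, possibly disconnected, surfaces of genus zero that span them. Here $\Sigma$ has $q$ boundary circles and no closed components. The map $X$ is weakly conformal, harmonic, smooth up to the boundary and monotone on each boundary circle. It is an immersion away from finitely many branch points.
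\end{thm}
By Lemma \ref{area facts}(b), $\Area(X)$ equals the spanning area $\A$ of the curves. The Gauss curvature $K_\Sigma$ is nonpositive. The Gauss--Bonnet formula for branched minimal surfaces says that $\int_{\partial\Sigma}k_g\,ds+\int_\Sigma K_\Sigma\,dA-2\pi\chi(\Sigma)$ is the sum of the orders of the branch points, weighted by $2\pi$ in the interior and by $\pi$ on the boundary. Hence
\begin{equation}\label{GB}
\int_{\partial\Sigma}k_g\,ds\geq2\pi\chi(\Sigma)\geq2\pi(2-q).
\end{equation}

\section{The length estimate and existence}

\subsection*{The heat kernel of the moving curve}
Let $\gamma$ be a smooth solution on $[0,t_1]$, regarded as a periodic map on the strip $\R\times[0,t_1]$. On this strip $\partial_t-\partial_s^2$ is uniformly parabolic with smooth periodic coefficients, so it has a positive fundamental solution \cite{Friedman}. Thus each point $P=(u,t)$ with $t>0$ determines a probability measure $\mu_P$ on $\R$, with positive continuous density, such that
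\[
f(P)=\int f(\cdot,0)\,d\mu_P
\]
for bounded solutions of $f_t=f_{ss}$. By the maximum principle,
\begin{equation}\label{super}
f(P)\geq\int f(\cdot,0)\,d\mu_P
\end{equation}
if $f$ is bounded, continuous, and for $t>0$ locally a minimum of finitely many smooth supersolutions.

For $a\in\R$ put $\phi_a(P)=\mu_P((a,\infty))\in(0,1)$. This is the solution whose initial value is a unit step at $a$.

\subsection*{The barrier}
Sun \cite[\S7]{Sun1} bounded $|x_s|$ from below, for a coordinate function $x$, with a sine barrier that goes back to Grayson \cite{Grayson2}. We apply a scale invariant version to $\phi_a$. The result resembles Bamler's gradient estimate for super Ricci flows \cite{Bamler}, with the inequality reversed.

\begin{lem}\label{steep}
Along any arc of $\gamma(t)$ of length $\ell$, the function $\log\tan(\pi\phi_a/2)$ increases by at least $\ell/\sqrt{2t}$.
\end{lem}
\begin{proof}
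Let $s_0$ be the signed arc length from $a$ at time $0$. For $\epsilon>0$ let $\phi$ be the bounded solution with initial value $\frac2\pi\arctan e^{s_0/\sqrt{2\epsilon}}$. Put
\[
w=\phi_s,\qquad b=\lambda\sin(\pi\phi),\qquad\lambda=\frac1{\pi\sqrt{2(t+\epsilon)}}.
\]
Then $w=b>0$ at $t=0$. The function $w$ is bounded and, by \eqref{commute}, solves $w_t=w_{ss}+k^2w$. So $w>0$ and $w_t\geq w_{ss}$. Since $\lambda'=-\pi^2\lambda^3$ and $0<b\leq\lambda$,
\[
b_t-b_{ss}=\pi^2b\,(w^2-\lambda^2)\leq\pi^2b\,(w+b)(w-b).
\]
Thus $(\partial_t-\partial_s^2)(w-b)\geq-\pi^2b(w+b)(w-b)$, and the maximum principle gives $w\geq b$. This says
\[
\partial_s\log\tan(\pi\phi/2)\geq\frac1{\sqrt{2(t+\epsilon)}}.
\]
Integrate along the arc and let $\epsilon\to0$. By dominated convergence $\phi\to\phi_a$ pointwise for $t>0$.
\end{proof}

\subsection*{Proof of Theorem \ref{length}}
\begin{lem}\label{spread}
Let $P=(u,t)$. If $I\subset\R$ is an interval and $\gamma_0(I)$ lies in a ball of radius $\sqrt t$, then $\mu_P(I)\leq15/16$.
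\end{lem}
\begin{proof}
Let $y=\gamma-\gamma(P)$ and $Y=y(\cdot,0)$, and write $\tau$ for the time variable. The functions $y$ and $|y|^2+2\tau$ are solutions. Since
\[
(\partial_\tau-\partial_s^2)|y|^4=-4|y|^2-8(y\cdot\gamma_s)^2\geq-12|y|^2,
\]
the function $|y|^4+12\tau|y|^2+12\tau^2$ is a supersolution. Hence, with all integrals taken against $\mu_P$,
\[
\int Y=0,\qquad\int|Y|^2=2t,\qquad\int|Y|^4\leq12t^2 .
\]
Suppose that $\eta:=\mu_P(\R\setminus I)<1/16$. By the Cauchy--Schwarz inequality,
\[
B:=\int_{\R\setminus I}|Y|^2\leq\sqrt{12\eta}\;t,
\qquad
\Big|\int_IY\Big|^2=\Big|\int_{\R\setminus I}Y\Big|^2\leq\eta B .
\]
Conditioned on $I$, the variable $Y$ lies in a ball of radius $\sqrt t$, so its variance is at most $t$. Therefore $\int_I|Y|^2\leq t+\eta B/(1-\eta)$, and
\[
2t\leq t+\frac B{1-\eta}\leq t+\frac{16}{15}\cdot\frac{\sqrt3}2\,t<2t .
\]
This is a contradiction.
\end{proof}

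\begin{proof}[Proof of Theorem \ref{length}]
Take a partition that realizes $m=\cov(\gamma_0,\sqrt t)$, and lift its division points to an increasing sequence $a_i$ with $a_{i+m}=a_i+2\pi$. Let
\[
Z_i=\{u\in\R:\ 1/32\leq\phi_{a_i}(u,t)\leq31/32\}.
\]
By Lemma \ref{steep}, $Z_i$ is an arc of length at most $2\sqrt{2t}\log\cot(\pi/64)<9\sqrt t$.

For fixed $u$, the number $\phi_{a_i}(u,t)$ decreases from $1$ to $0$ as $i$ runs through $\mathbb Z$. If $u$ belonged to no $Z_i$, we would have $\mu_{(u,t)}([a_i,a_{i+1}])>15/16$ for some $i$, against Lemma \ref{spread}. So the $Z_i$ cover $\R$. Since $Z_{i+m}=Z_i+2\pi$, the arcs $Z_1,\dots,Z_m$ cover $S^1$. This proves the length bound.

Since $L'=-\int k^2ds$, there is a time in $[t/2,t]$ at which $\int k^2ds\leq2L(\gamma(t/2))/t$. At that time
\[
\Big(\int k\,ds\Big)^2\leq\frac2tL(\gamma(t/2))^2\leq81\,\cov(\gamma_0,\sqrt{t/2})^2 .
\]
The total curvature is nonincreasing, so the second bound follows.
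\end{proof}

\subsection*{Compactness}
If $\gamma^j_0\to\gamma_0$ uniformly, then for each $r>0$,
\begin{equation}\label{usc}
\cov(\gamma^j_0,r)\leq\cov(\gamma_0,r)<\infty\quad\text{for large }j.
\end{equation}
So Theorem \ref{length} and \eqref{Lipschitz constant} pass to the limit. Every limit flow of $\gamma_0$ has nonincreasing length, and for regular times $t\geq t_0>0$,
\begin{equation}\label{limit bounds}
L(\gamma(t))\leq9\sqrt{t_0}\,\cov(\gamma_0,\sqrt{t_0}),\qquad C(t_0)\leq9\,\cov(\gamma_0,\sqrt{t_0/2}).
\end{equation}
By the maximum principle it lies in the convex hull of $\gamma_0$, and $T\leq(\diam\gamma_0)^2/2$.

\begin{prop}\label{compactness}
Let $\gamma^j$ be limit flows of closed curves $\gamma^j_0$ that converge uniformly in $\R^N$. Then a subsequence of $\gamma^j$ converges to a weak flow.
\end{prop}
\begin{proof}
Extend the length of $\gamma^j$ to a nonincreasing function $L_j$ on $(0,\infty)$. By \eqref{usc}, \eqref{limit bounds} and Helly's theorem, we may assume that $T_j\to T$ and that $L_j$ converges pointwise to a finite nonincreasing function $\Lambda$.

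Let $t\in(0,T)$ be a point where $\Lambda$ is differentiable, and put $M=2|\Lambda'(t)|+1$. Choose $h\in(0,t)$ with $2h<1/(8M^2)$ and $\Lambda(t-h)-\Lambda(t)<Mh/2$. For large $j$,
\[
\int_{t-h}^t\int_{\gamma^j(\tau)}k^2\,ds\,d\tau\leq L_j(t-h)-L_j(t)<Mh/2 .
\]
So $\gamma^j$ has a regular time in $[t-h,t-h/2]$ at which $\int k^2ds\leq M$. By Lemma \ref{energy} and Definition \ref{def weak}(i), $\gamma^j$ is regular on $[t-h/4,t+h]$ with uniformly bounded curvature. Its length there is bounded above, and is bounded below by Fenchel's inequality. If we parametrize $\gamma^j(t)$ with constant speed, a subsequence converges smoothly near time $t$.

Countably many such neighborhoods cover almost all of $(0,T)$. Take a diagonal subsequence. Let $\Reg$ be the set of all times in $(0,T)$ near which it converges smoothly, up to reparametrization, to a solution $\gamma$. This set is open and has full measure.

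Let $t_1\in\Reg$, and let the maximal smooth solution from $\gamma(t_1)$ be defined on $[t_1,b)$. By continuous dependence and Definition \ref{def weak}(i) for $\gamma^j$, the flows $\gamma^j$ converge to it on compact subintervals. Thus $b\leq T$, $[t_1,b)\subset\Reg$ and $b\notin\Reg$. This proves (i) for $\gamma$.

For $t\in\Reg\cup(T,\infty)$ we have $d(\gamma^j(t),\gamma(t))\to0$. So (ii) follows from \eqref{limit bounds} at these times, and at time $T$ by letting $t$ decrease to $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Apply Proposition \ref{compactness} to the admissible flows. The limit lies in the convex hull of $\gamma_0$, hence in $\R^n$.
\end{proof}

\section{The stability estimate}

\subsection*{Evolution of the spanning area}
Let $\gamma^1,\dots,\gamma^q$ be weak flows with extinction times $T_1,\dots,T_q$. By Lemma \ref{area facts}(a) and Definition \ref{def weak}(ii), the function
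\[
A(t)=\A(\gamma^1(t),\dots,\gamma^q(t))
\]
extends to a locally Lipschitz function on $(0,\infty)$. For admissible flows it is Lipschitz on $[0,\infty)$. Let $q(t)$ be the number of indices $i$ with $T_i>t$. When $q(t)=0$ we have $A(t)=0$.

\begin{prop}\label{area inequality}
For almost every $t$ with $q(t)\geq1$,
\[
A'(t)\leq2\pi\big(q(t)-2\big).
\]
\end{prop}
\begin{proof}
Extinct curves may be dropped, by Lemma \ref{area facts}(b), and almost every time is regular for all the others. So it suffices to show, for $q$ smooth solutions on a compact interval $[t_1,t_2]$, that
\begin{equation}\label{integrated}
A(t_2)-A(t_1)\leq2\pi(q-2)(t_2-t_1).
\end{equation}
Replace $\gamma^i(t_1)$ by $(\gamma^i(u,t_1),\epsilon\cos u,\epsilon\sin u,i\epsilon)$. For small $\epsilon$ the flows of these curves exist on $[t_1,t_2]$, and they converge smoothly to the $\gamma^i$ as $\epsilon\to0$. They are embedded by Theorem \ref{sun}, and they lie in distinct parallel hyperplanes. So in proving \eqref{integrated} we may assume that the curves are embedded and disjoint at all times.

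Fix a time $t$ at which $A$ is differentiable, and let $X:\Sigma\to\R^N$ be given by Theorem \ref{douglas}. There is a smooth isotopy $\Psi_h$ of $\R^N$, with $\Psi_0$ the identity, such that $\Psi_h(\gamma^i(u,t))=\gamma^i(u,t+h)$ for all $i$ and $u$. Then
\[
A(t+h)\leq\Area(\Psi_h\circ X),
\]
with equality at $h=0$. Let $\nu$ be the outward unit conormal. Since $X$ is weakly conformal and harmonic, the first variation formula and \eqref{GB} give
\[
A'(t)\leq\int_{\partial\Sigma}\gamma_{ss}\cdot\nu\,ds=-\int_{\partial\Sigma}k_g\,ds\leq2\pi(q-2).
\]
Integrating in $t$ proves \eqref{integrated}.
\end{proof}

\begin{cor}\label{polygon}
For admissible flows,
\[
T_1\leq T_2+\dots+T_q+\frac{A(0)}{2\pi}.
\]
\end{cor}
\begin{proof}
We may assume that $T_1$ is the largest of the $T_i$. Integrating over $[0,T_1]$ gives $0\leq A(0)+2\pi(T_1+\dots+T_q-2T_1)$.
\end{proof}

\subsection*{Proof of Theorem \ref{stability}}
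Suppose first that $\alpha$ and $\beta$ are admissible flows. Let $a_1,\dots,a_m$ be the division points of the partition, and consider the graph
\[
G=\big(S^1\times\{0,1\}\big)\cup\bigcup_i\big(\{a_i\}\times[0,1]\big)\subset S^1\times[0,1].
\]
Map $G$ to Euclidean space by $\alpha_0$ and $\beta_0$ on the two circles, and linearly on the segments. The boundary of the rectangle $I_i\times[0,1]$ is mapped to a Lipschitz loop $c_i$ in the $i$-th ball.

Remove a small disc from each rectangle. What remains is a sphere with $m+2$ holes, and it has a Lipschitz retraction onto $G$. Hence
\[
\A(\alpha_0,\beta_0,c_1,\dots,c_m)=0 .
\]
Given $\epsilon>0$, choose admissible curves $c_i'$ within distance $\epsilon$ of $c_i$, both uniformly and in $d$. Their extinction times satisfy $\tau_i\leq(r_i+\epsilon)^2/2$.

Let $A(t)$ be the spanning area of the flows of $\alpha_0,\beta_0,c_1',\dots,c_m'$. Then $A(0)\leq m\epsilon$. By Proposition \ref{area inequality}, for almost every $t>0$,
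\[
A'(t)\leq2\pi\,\#\{i:\tau_i>t\}.
\]
For $t\geq\max\tau_i$ the small loops are extinct, and therefore
\[
d(\alpha(t),\beta(t))=A(t)\leq m\epsilon+2\pi\sum_i\tau_i\leq m\epsilon+\pi\sum_i(r_i+\epsilon)^2 .
\]
Corollary \ref{polygon} gives $|T_\alpha-T_\beta|\leq\sum\tau_i+m\epsilon/(2\pi)$. Let $\epsilon\to0$.

In general $\alpha$ and $\beta$ are limits of admissible flows. For any $\epsilon>0$ their initial curves eventually satisfy the hypothesis with radii $r_i+\epsilon$. Pass to the limit, and then let $\epsilon\to0$. This proves the bound on the extinction times, and the bound on $d$ for almost every $t>\max r_i^2/2$. The remaining times follow by continuity. \qed

\section{Uniqueness and continuous dependence}

\subsection*{Curves at distance zero}
To use Theorem \ref{stability} we must know that $d$ distinguishes immersed curves, including curves that overlap themselves. We reduce this to a fact about trees.

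\begin{lem}\label{tree}
Let $a$ be a continuous map from $[v,w]$ to a locally finite tree, with $a(v)=a(w)$, and let $0<\ell\leq w-v$. Then $a(v')=a(w')$ for some $v',w'\in[v,w]$ with $\ell/2\leq w'-v'\leq\ell$.
\end{lem}
\begin{proof}
By compactness we may assume that $w-v$ is minimal among pairs with equal values and with difference at least $\ell$. It suffices to find a pair with equal values whose difference lies in $[(w-v)/2,\,w-v)$, since by minimality that difference is less than $\ell$.

If $a$ takes the value $x=a(v)$ at an interior point, use the longer of the two subintervals. Otherwise $a((v,w))$ lies in one component of the complement of $x$, so $a$ leaves $x$ and returns to it along the same short segment. A point of that segment close enough to $x$ is visited both in the first quarter and in the last quarter of $(v,w)$.
\end{proof}

\begin{prop}\label{rigidity}
If $\alpha,\beta$ are smooth immersed closed curves in $\R^N$ with $d(\alpha,\beta)=0$, then $\beta$ is a reparametrization of $\alpha$.
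\end{prop}
\begin{proof}
Parametrize both curves by arc length, as maps on $\R$ with periods $L_\alpha$ and $L_\beta$. Choose $\ell>0$ such that, for both curves, each arc of length at most $\ell$ has a chord at least half as long. Let $0<\eta<\ell/8$ and $\delta=\eta/\sqrt N$. After possibly reversing $\beta$, there is a Lipschitz homotopy $H$ from $\alpha$ to $\beta$ of area less than $\delta^2/N^2$.

We push $H$ into a grid, as in the deformation theorem \cite{FF}. Let $G$ be the $1$-skeleton of the cubical grid with vertices $\delta\mathbb Z^N$. Let $W$ be the set of points with at least two coordinates in $\delta(\mathbb Z+\frac12)$. The projection of the image of $H$ to each coordinate $2$-plane has measure less than $\delta^2/N^2$. So we can translate $G$ and $W$ together so that $H$ misses $W$. Successive radial projections from the centers of the faces of dimensions $N,\dots,2$ retract $\R^N\setminus W$ onto $G$, and they move points by at most $\eta$ in total.

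Lift the resulting homotopy to the universal cover $p:\widetilde G\to G$, which is a tree. We obtain paths $a,b:\R\to\widetilde G$ and a deck transformation $g$ such that
\begin{gather*}
|p\circ a-\alpha|\leq\eta,\qquad|p\circ b-\beta|\leq\eta,\\
a(u+L_\alpha)=g\,a(u),\qquad b(v+L_\beta)=g\,b(v).
\end{gather*}

\begin{clm}
If $a(u)=a(u')$, then $|u-u'|\leq4\eta$. The same holds for $b$.
\end{clm}
\begin{proof}[Proof of the claim]
We have $|\alpha(u)-\alpha(u')|\leq2\eta$, which gives the claim if $|u-u'|\leq\ell$. If $|u-u'|>\ell$, Lemma \ref{tree} gives another such pair with difference in $[\ell/2,\ell]$. This is impossible because $\ell/2>4\eta$.
\end{proof}

In particular $g$ is not the identity. So it has no fixed point, and it translates a line in $\widetilde G$, its axis. Both paths run from one end of the axis to the other and pass through all its points.

For $x$ on the axis, let $U(x)$ and $V(x)$ be the first parameters at which $a$ and $b$ reach $x$. These functions are increasing, and $|\alpha(U(x))-\beta(V(x))|\leq2\eta$. By continuity $a(U(x-))=a(U(x+))=x$, so the jumps of $U$ are at most $4\eta$. The same holds for $V$.

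Fill the jumps of $x\mapsto(U(x),V(x))$ with segments. This gives a curve in the $(u,v)$-plane along which $u$ and $v$ are nondecreasing and $|\alpha(u)-\beta(v)|\leq10\eta$. It is invariant under translation by $(L_\alpha,L_\beta)$. Translate it by an element of $L_\alpha\mathbb Z\times L_\beta\mathbb Z$ so that it meets $[0,L_\alpha]\times[0,L_\beta]$, and parametrize it by $\xi=u+v$.

Let $\eta\to0$ along a sequence for which the orientation of $\beta$ is fixed. By the Arzel\`a--Ascoli theorem we get nondecreasing Lipschitz functions with $u(\xi)+v(\xi)=\xi$ and $\alpha(u(\xi))=\beta(v(\xi))$. Both curves have unit speed, so $u'=v'$ almost everywhere. Thus $v-u$ is constant, and the translation invariance gives $L_\alpha=L_\beta$.
\end{proof}

\begin{cor}\label{coincide}
For two weak flows $\gamma$ and $\sigma$, the function $d(\gamma(t),\sigma(t))$ is nonincreasing. If it tends to $0$ as $t\to0$, the two flows are the same.
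\end{cor}
\begin{proof}
The first statement is Proposition \ref{area inequality} with $q=2$. In the second case the function vanishes identically. The extinction times are then equal, since between them its derivative would be at most $-2\pi$. By Proposition \ref{rigidity}, the curves agree at all common regular times.

Let $t$ be regular for $\gamma$. The same component of the regular set contains an earlier time that is regular for $\sigma$. By Definition \ref{def weak}(i) and the uniqueness of smooth solutions, $t$ is regular for $\sigma$. The converse holds by symmetry.
\end{proof}

\subsection*{Proof of Theorem \ref{main}(b) and (d)}
\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $\gamma$ be a limit flow of the thin curve $\gamma_0$, and let $\gamma^j$ be as in the statement. By Proposition \ref{compactness}, every subsequence of $\gamma^j$ has a further subsequence that converges to a weak flow $\sigma$.

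Given $\epsilon>0$, choose a partition and numbers $r_i>\diam\gamma_0(I_i)$ with $\sum r_i^2<\epsilon$. For large $j$ the set $\gamma_0(I_i)\cup\gamma^j_0(I_i)$ lies in a ball of radius $r_i$. Theorem \ref{stability} gives, in the limit,
\[
d(\sigma(t),\gamma(t))\leq\pi\epsilon\quad\text{for almost every }t>\epsilon .
\]
Since $\epsilon$ is arbitrary, Corollary \ref{coincide} shows that $\sigma=\gamma$. Hence the whole sequence converges to $\gamma$. Taking $\gamma^j_0=\gamma_0$ and a constant sequence of limit flows proves uniqueness.
\end{proof}

\begin{rmk}\label{classical}
A smooth immersed closed curve is thin. Its wave approximations converge to it smoothly. So its limit flow agrees with the classical solution up to the first singular time.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{main}(d)]
Let $\sigma$ attain $\gamma_0$, and let $\gamma$ be the limit flow of $\gamma_0$. Take regular times $t_j\to0$ of $\sigma$. Homeomorphisms of $S^1$ are uniform limits of diffeomorphisms, so $\sigma(t_j)\to\gamma_0$ uniformly after smooth reparametrizations.

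By Remark \ref{classical} and Corollary \ref{coincide}, $\sigma(t_j+\cdot)$ is the limit flow of $\sigma(t_j)$. By part (b) these flows converge to $\gamma$. Definition \ref{def weak}(ii) then gives $d(\sigma(t),\gamma(t))=0$ for almost every $t$, and so $\sigma=\gamma$.
\end{proof}

\section{Convergence to the initial curve}

The parameter $u$ can degenerate arbitrarily quickly along the approximating flows. We use the median of the heat kernel instead. For a smooth solution and $t>0$, define $M(u)\in\R$ by
\[
\phi_{M(u)}(u,t)=1/2 .
\]
The function $\phi_a(u,t)$ is continuous, strictly decreasing in $a$, and strictly increasing in $u$ by Lemma \ref{steep}. So $M$ is continuous and strictly increasing. Also $M(u+2\pi)=M(u)+2\pi$. Thus $M$ is a homeomorphism of $S^1$.

\begin{prop}\label{initial}
Let $\gamma^j$ be smooth solutions in $\R^N$ on $[0,t_j]$, where $0<t_j\to0$. Suppose that $\gamma^j(0)$ converges uniformly to a reduced curve $\gamma_0$ in $\R^n$. Then the medians $M_j$ at time $t_j$ satisfy
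\[
\|\gamma^j(t_j)-\gamma_0\circ M_j\|_\infty\to0 .
\]
\end{prop}
\begin{proof}
For $P=(u,t_j)$, let $\Omega_j(u)$ be the component containing $P$ of the set
\[
\big\{P'\in\R\times[0,t_j]:\ |\gamma^j(P')-\gamma^j(P)|<3\sqrt{t_j}\big\},
\]
and put $B_j(u)=\{v:(v,0)\in\Omega_j(u)\}$. Define
\[
f=\min\Big\{1,\ \frac{|\gamma^j-\gamma^j(P)|^2+2t}{9t_j}\Big\}\ \text{ on }\Omega_j(u),
\qquad f=1\ \text{ elsewhere}.
\]
This function is continuous, and it equals $1$ near every point with $t>0$ of the relative boundary of $\Omega_j(u)$. So \eqref{sphere} and \eqref{super} give
\[
\mu_P(\R\setminus B_j(u))\leq f(P)=2/9 .
\]
In particular $M_j(u)$ lies between two points of $B_j(u)$. For $v\in B_j(u)$ we have $|\gamma^j(v,0)-\gamma^j(P)|<3\sqrt{t_j}$. Since $\gamma_0$ is uniformly continuous, it remains to prove the following.

\begin{clm}
$\sup_u\diam B_j(u)\to0$ as $j\to\infty$.
\end{clm}

Suppose not. Along a subsequence there are $u_j$ and $v_j,w_j\in B_j(u_j)$ with $w_j-v_j\geq c>0$. Join $(v_j,0)$ to $(w_j,0)$ by a simple polygonal arc in $\Omega_j(u_j)$ whose interior lies in $\{0<t<t_j\}$.

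If $w_j-v_j>2\pi$, this arc meets its translate by $2\pi$, because their endpoints alternate. Then $\Omega_j(u_j)$ is invariant under that translation, and we replace $w_j$ by $v_j+2\pi$ and choose a new arc. So, after translating and taking a subsequence, we may assume that $v_j\to v$ and $w_j\to w$, with $v<w\leq v+2\pi$. The images of the arcs have diameters tending to zero. Hence $\gamma_0(v)=\gamma_0(w)$.

The arc and the segment $[v_j,w_j]\times\{0\}$ bound a closed disc $D_j$ in the strip. Suitably parametrized, the loops $\gamma^j|_{\partial D_j}$ converge uniformly to $\gamma_0|_{[v,w]}$ followed by a constant path. For $P'\in D_j$, the solution $|\gamma^j-\gamma^j(P')|^2+2t$ attains its minimum over $D_j$ on $\partial D_j$. So $\gamma^j(P')$ lies within distance $\sqrt{2t_j}$ of $\gamma^j(\partial D_j)$.

Project the discs $\gamma^j|_{D_j}$ to $\R^n$. For large $j$ they lie in any given neighborhood of $\gamma_0([v,w])$, and their boundaries are homotopic there to $\gamma_0|_{[v,w]}$. This loop is therefore contractible in every neighborhood of its image, which is impossible because $\gamma_0$ is reduced.
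\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $\gamma$ be the limit of admissible flows $\gamma^j$. If $T=0$, choose $t_j\in(0,T_j)$ with $\diam\gamma^j(t_j)\to0$, using Theorem \ref{sun}. Proposition \ref{initial} then shows that $\gamma_0$ is constant. A constant curve is not reduced, so $T>0$.

Let $\tau_i\to0$ be any sequence of regular times. Choose $j_i\to\infty$ so that $\gamma^{j_i}(\tau_i)$ is within uniform distance $1/i$ of a reparametrization of $\gamma(\tau_i)$. By Proposition \ref{initial}, $\gamma(\tau_i)\to\gamma_0$ uniformly up to homeomorphisms of $S^1$. So $\gamma$ attains $\gamma_0$.
\end{proof}

\section{Examples and applications}

\subsection*{Thin curves and locally injective curves}
\begin{proof}[Proof of Proposition \ref{examples}(a)]
If $\gamma_0$ has finite $p$-variation, then $\sum(\diam\gamma_0(I_i))^p\leq V$ for some $V$ and all partitions. Hence
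\[
\sum_i(\diam\gamma_0(I_i))^2\leq V\max_i(\diam\gamma_0(I_i))^{2-p},
\]
which tends to zero with the mesh. A $C^{0,\theta}$ curve has finite $1/\theta$-variation. Finally, $Q$ is an infimum of continuous functions on $C^0(S^1,\R^n)$. So each set $\{Q<\epsilon\}$ is open, and it contains all smooth curves.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}(b)]
Choose $\ell>0$ so that $\gamma_0$ is injective on every closed interval of length $\ell$. Put
\[
\eta=\min\{|\gamma_0(u)-\gamma_0(u')|:\ \ell/2\leq|u-u'|\leq\ell\}>0 .
\]
The image of $\gamma_0$ is a finite union of arcs, so it has covering dimension one. It is therefore covered by finitely many open subsets of $\R^n$ of diameter less than $\eta$, no three of which meet. Let $U$ be their union. A partition of unity gives a map $f$ from $U$ to the nerve of the cover, which is a finite graph. The fibers of $f$ have diameter less than $\eta$.

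Suppose that a loop $\gamma_0|_{[v,w]}$ is contractible in $U$. Then $w-v>\ell$, and $f\circ\gamma_0|_{[v,w]}$ lifts to a loop in a tree. Lemma \ref{tree} contradicts the choice of $\eta$.
\end{proof}

\subsection*{Brownian loops}
For the standard properties of Brownian motion used here, see \cite{MP}. The first part of the proof follows L\'evy's argument that a planar Brownian path has zero area.

\begin{proof}[Proof of Proposition \ref{examples}(c)]
Define $Q$ for paths on an interval as for closed curves. Let $X,X',X''$ be its values for a Brownian motion restricted to $[0,1]$, $[0,\frac12]$ and $[\frac12,1]$. The variable $X$ is at most the squared diameter of the path. So it has finite variance, and it is less than any given $\epsilon>0$ with positive probability.

We have $X\leq X'+X''$, where $X'$ and $X''$ are independent and distributed as $X/2$. The two sides have the same mean, so they are equal almost surely. Then $\operatorname{Var}X=\frac12\operatorname{Var}X$. Thus $X$ is constant, and the constant is $0$. Each half of a Brownian loop, the second one run backwards, has a law that is absolutely continuous with respect to Wiener measure. So the loop is almost surely thin.

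Let $Z$ be the projection of the loop to the first two coordinates, and fix a rational $a\in(0,2\pi)$. Put $r_i=2^{-i}$ and $z_i^\pm=Z(a)\pm(2r_i,0)$. Points are polar for planar Brownian motion. So almost surely $Z$ misses all the $z_i^\pm$ and visits $Z(a)$ only at the parameter $a$. Let $\omega_i$ be the difference of the winding numbers of $Z$ about $z_i^+$ and $z_i^-$.

\begin{clm}
Almost surely $\omega_i\neq0$ for infinitely many $i$.
\end{clm}
\begin{proof}[Proof of the claim]
For large $i$, condition on the path outside $(a,a+r_i^2)$. After translation and scaling, the remaining piece is a Brownian bridge of unit duration from $0$ to a point $y$. With probability bounded below, $|y|\leq1$. For such $y$, each of the following events has conditional probability bounded below:
\begin{itemize}
\item the bridge closely follows the segment from $0$ to $y$;
\item it closely follows a fixed loop that winds once about $(2,0)$ and not about $(-2,0)$, and then that segment.
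\end{itemize}
The two events give different values of $\omega_i$. So $\mathbb P(\omega_i\neq0)\geq c>0$, and the event in the claim has probability at least $c$.

For small $\delta>0$, close up $Z|_{[a-\delta,a+\delta]}$ with a chord. As a cycle, this differs from $Z$ by a loop that almost surely misses $Z(a)$. So it gives the same $\omega_i$ for large $i$. Up to a null set, the event in the claim therefore depends only on the germ of $Z(a+\cdot)-Z(a)$ at $0$. Near $0$ the law of this process is absolutely continuous with respect to that of two-sided Brownian motion. Blumenthal's zero-one law finishes the proof.
\end{proof}

Almost surely these statements hold for all rational $a$ at once. Consider any loop $Z|_{[v,w]}$ with $v<w\leq v+2\pi$. Choose $a$ in $(v,w)$ modulo $2\pi$. The complementary loop $Z|_{[w,v+2\pi]}$ misses $Z(a)$, so it has the same winding number about $z_i^+$ and $z_i^-$ for large $i$. By the claim, $Z|_{[v,w]}$ has nonzero winding number about some point $z$. Thus every subloop of the Brownian loop is noncontractible in the complement of some $\{z\}\times\R^{n-2}$.
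\end{proof}

\subsection*{A curve with two limit flows}
\begin{proof}[Proof of Proposition \ref{examples}(d)]
Let $\gamma_0:S^1\to[0,1]^2$ be Moore's closed version of the Hilbert curve \cite[Chapter 2]{Sagan}. For each $j\geq1$ it maps $4^j$ consecutive equal arcs onto the $4^j$ dyadic squares of side $2^{-j}$, and cyclically consecutive squares share a side. In particular $\gamma_0\in C^{0,1/2}$.

The centers of these squares, taken in order, form a simple closed polygon. Its neighborhood of radius $2^{-j-2}$ in the maximum norm is an annulus that fills half of each square. Round off the corners of its two boundary curves. We get two sequences of smooth embedded curves that, suitably parametrized, converge uniformly to $\gamma_0$, and whose enclosed areas differ by $\frac12+o(1)$.

A smooth embedded planar curve that encloses area $S$ shrinks to a point at time $S/(2\pi)$ \cite{GH,Grayson}. Its classical flow is a weak flow, and it is the limit flow by Theorem \ref{main}(d). By Theorem \ref{main}(b) we can replace our curves by wave approximations while changing their extinction times by $o(1)$. Theorem \ref{main}(a) then gives two limit flows of $\gamma_0$ whose extinction times differ by $1/(4\pi)$.
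\end{proof}

\subsection*{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{subadditive}]
The concatenation is thin. If the curves are Lipschitz, then $\A(\alpha_0*\beta_0,\alpha_0,\beta_0)=0$, because a sphere with three holes retracts onto a figure eight. Approximate the three curves by admissible curves, uniformly and in $d$, and apply Corollary \ref{polygon} and Theorem \ref{main}(b). In general, approximate $\alpha_0$ and $\beta_0$ by inscribed polygons through the base point and use Theorem \ref{main}(b) again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{round}]
By Theorem \ref{sun}, or by \cite{GH,Grayson}, there is a time $t_1>0$ at which the classical flow of $\gamma_0$ has a planar projection that is an embedding with positive curvature. This condition is open in $C^2$. By Theorem \ref{main}(b) and Remark \ref{classical}, there is $\epsilon>0$ such that every limit flow in question is regular and admissible at time $t_1$. By Corollary \ref{coincide} it is an admissible flow from then on. By \cite{Sun2}, every admissible flow shrinks to a round point.
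\end{proof}

\end{document}
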